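\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Teich}{\operatorname{\sf Teich}}
\newcommand{\Mon}{\operatorname{\sf Mon}}
\newcommand{\Diff}{\operatorname{\sf Diff}}
\newcommand{\Kum}{\operatorname{Kum}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
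\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1:}}

\begin{document}

\begin{center}
{\LARGE\bf Diffeomorphisms and monodromy\\[1mm] of hyperk\"ahler manifolds\\[4mm]}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract.}
Verbitsky proved that the monodromy group of a hyperk\"ahler manifold has finite index in the group of isometries of $H^2$ induced by diffeomorphisms. We show that this index is $1$ for all generalized Kummer varieties and for the Hilbert schemes of an even number of points on a K3 surface. In these cases the Torelli group permutes transitively the components of the Teichm\"uller space which have the given deformation type. For the other known hyperk\"ahler manifolds the index is at most $2$. The main step is an analogue of Donaldson's theorem that no diffeomorphism of a K3 surface acts on $H^2$ as $-1$. We prove it using a $\Z/4$-valued index of real Dirac operators on a mapping torus.}

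\tableofcontents

\bigskip

All hyperk\"ahler manifolds below are compact and simply connected, with $h^{2,0}=1$. The complex dimension is $2n$.

\section{The image of the mapping class group}

Let $M$ be a hyperk\"ahler manifold, and let $\Lambda=H^2(M,\Z)$, with the Bogomolov--Beauville--Fujiki form $q$. The {\bf mapping class group} $\Gamma=\Diff/\Diff_0$ acts on $\Lambda$ through a homomorphism $\Phi:\Gamma\to O(\Lambda)$. Its kernel $K$ is the {\bf Torelli group}. We write $O^+(\Lambda)$ for the group of isometries preserving the orientation of positive 3-planes in $\Lambda_\R$. It does not contain $-1$.

\begin{definition}
Let $\Teich$ be the space of complex structures of hyperk\"ahler type on $M$ up to isotopy, and $I$ the given one. Let $\Mon_I\subset\Gamma$ be the stabilizer of the connected component of $I$. The {\bf monodromy group} is $\Mon^2=\Phi(\Mon_I)$. We denote by $\Teich'\subset\Teich$ the union of the components whose points are deformation equivalent to $(M,I)$.
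\end{definition}

By \cite[Theorems 1.1, 2.6, 3.1]{Ve}, both inclusions
\[
\Mon^2\subset\Phi(\Gamma)\subset O(\Lambda)
\]
have finite index, and $K$ acts on $\pi_0(\Teich)$ with finitely many orbits and finite stabilizers. Bakker and Lehn \cite{BL} treat the monodromy of singular symplectic varieties. For $b_2\geq5$ there are finitely many deformation types in each dimension \cite{EFGMS,EM}, so the indices are bounded in terms of $n$. A classification for $b_2\geq 5$ is outlined in \cite{JS}; we do not use it. The kernel $K$ was studied in \cite{KS,Ha}.

The smallest of the three groups has been computed in all known examples.

\begin{theorem}[\cite{M2,M4,Mo,MR,On}]\label{known}
Let $n\geq2$. Then $\Mon^2$ consists of
\begin{itemize}
\item all $g\in O^+(\Lambda)$ acting on $\Lambda^*/\Lambda$ as $\pm1$, for the type $K3^{[n]}$;
\item all $g\in O^+(\Lambda)$ acting on $\Lambda^*/\Lambda$ as $\det g$, for the type $\Kum_n$;
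\item all of $O^+(\Lambda)$, for the types OG6 and OG10.
\end{itemize}
\end{theorem}

The middle group depends only on the smooth manifold. For a K3 surface it equals $\Mon^2=O^+(\Lambda)$, by \cite{Bo} and Donaldson's gauge-theoretic theorem \cite{Do} that $-1\notin\Phi(\Gamma)$. We know of no earlier computation of $\Phi(\Gamma)$ in higher dimension. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a hyperk\"ahler manifold of dimension $2n\geq4$.
\begin{description}
\item[(i)] If $M$ has type $\Kum_n$, or type $K3^{[n]}$ with $n$ even, then
$\Phi(\Gamma)=\Mon^2$.
\item[(ii)] If $M$ has type $K3^{[n]}$ with $n$ odd, OG6 or OG10, then
$\Phi(\Gamma)\subset\pm\Mon^2$.
\end{description}
\end{theorem}

For OG6 and OG10 this is immediate from Theorem \ref{known}; they are listed for completeness. The finiteness theorem of \cite{Ve} now takes a sharp form.

\begin{theorem}\label{components}
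In case (i) of Theorem \ref{main}, $K$ acts transitively on $\pi_0(\Teich')$. In case (ii) it has at most two orbits. For the type $K3^{[n]}$ with $n$ even, the action is simply transitive and $\Gamma\cong K\rtimes\Mon^2$. If in addition $n=2$ or $n\geq10$, then the whole marked moduli space $\Teich/K$ is connected.
\end{theorem}

\begin{remark}
The Kummer case is decided by the cohomology ring (Section \ref{s:kummer}). For Hilbert schemes, the ring leaves one possibility open (Section \ref{s:ring}): a diffeomorphism acting on each $H^{2j}$ as $(-1)^j$. This operator preserves the products and the Pontryagin classes. In Section \ref{s:index} we find an obstruction to realizing it on a spin manifold of real dimension $8k$. In Section \ref{s:class} we show that the obstruction does not vanish for $K3^{[2k]}$.
\end{remark}

\section{Odd cohomology and generalized Kummer varieties}\label{s:kummer}

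By \cite{LL} and \cite[Section 3]{V}, the Lie algebra generated by the Lefschetz $\mathfrak{sl}_2$-triples of $M$ contains $\mathfrak{so}(\Lambda_\R)$ as the semisimple part of its degree zero subalgebra. This subalgebra $\mathfrak{so}(\Lambda_\R)$ acts on $H^*(M,\R)$ by derivations, and contains the Weil operator $W$, equal to $\sqrt{-1}(r-s)$ on $H^{r,s}$. Every graded ring automorphism normalizes it.

\begin{claim}\label{odd}
Let $M$ be any hyperk\"ahler manifold with $H^{\rm odd}(M,\R)\neq0$. Let $\phi$ be a graded ring automorphism of $H^*(M,\R)$ preserving $q$. Then $\phi$ preserves the orientation of positive 3-planes.
\end{claim}

\begin{proof}
Suppose it does not. Let $\omega$ be a K\"ahler class and $\Omega$ the class of the symplectic form. After composing $\phi$ with an element of the connected group with Lie algebra $\mathfrak{so}(\Lambda_\R)$, we may assume that it sends $(\omega,\Re\Omega,\Im\Omega)$ to $(\omega,\Re\Omega,-\Im\Omega)$. Then $\phi W\phi^{-1}$ and $-W$ are elements of $\mathfrak{so}(\Lambda_\R)$ which agree on $H^2$, so they are equal. Hence $\phi(H^{r,s})=H^{s,r}$.

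Take $0\neq x\in H^{r,s}$ with $d=r+s$ odd and minimal. Both $x$ and $\phi(x)$ are primitive. As $\phi$ fixes $\omega$, the integral $\int x\bar x\,\omega^{2n-d}$ is the same for $x$ and for $\phi(x)$. Since $r-s$ is odd, this contradicts the Hodge--Riemann relations.
\end{proof}

Now let $M$ be the generalized Kummer variety of an abelian surface $A$. Put $N=n+1$ and $P=H^1(A,\Z)$, with $\bigwedge^4P=\Z$ and $P^*=H^3(A,\Z)$. Then
\[
\Lambda=\textstyle\bigwedge^2P\oplus\Z\xi,\qquad q(y+t\xi)=y\wedge y-2Nt^2 .
\]
Let $L$ be $H^3(M,\Z)$ modulo torsion. We use O'Grady's description of the cup product on $L$.

\begin{theorem}[\cite{OG}]\label{ogrady}
There are an isomorphism $L\cong P^*\oplus P$ and a rational number $C\neq0$ such that
$\int_M ab\,x^{2n-3}=C\,q(x)^{n-2}\tau_x(a,b)$ for all $a,b\in L$ and $x\in\Lambda$. Here, for $x=y+t\xi$,
\[
\tau_x\big((\alpha,\beta),(\alpha',\beta')\big)
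=y(\alpha,\alpha')+N\,y\wedge\beta\wedge\beta'+Nt\big(\alpha(\beta')-\alpha'(\beta)\big).
\]
\end{theorem}

\begin{remark}
Up to the sign of $\beta$, the pair $(\alpha,\beta)$ stands for $\mu(\alpha)+\frac12\nu(\beta)$. The class $\mu(\alpha)$ comes from the symmetric product. The class $\nu(\beta)$ is pushed forward from the exceptional divisor, where $\beta$ is evaluated at the double point. In terms of $\mu$ and $\nu$, the first two coefficients are in the ratio $1:4N$. The third is then determined up to sign, because the Pfaffian of $\tau_x$ is proportional to $q(x)^2$.
\end{remark}

\begin{theorem}\label{kummer}
Let $M$ be of type $\Kum_n$, $n\geq2$. Then every graded ring automorphism $\phi$ of $H^*(M,\Z)$ acts on $\Lambda$ by an element $g\in\Mon^2$.
\end{theorem}

\begin{proof}
By the Fujiki relation, $g$ preserves $q$ up to sign. The signature is $(3,4)$, so $g$ is an isometry and $\phi$ preserves $\int_M$. Claim \ref{odd} gives $g\in O^+(\Lambda)$. It remains to show that $g$ acts on $\Lambda^*/\Lambda$ as $\epsilon=\det g$.

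\step1 Regard bilinear forms on $L$ as maps $L\to L^*$. The automorphism $\phi$ acts on them, and takes $\tau_x$ to $\tau_{gx}$. Let $u$ be the form $\alpha(\beta')+\alpha'(\beta)$. We prove that $\phi(u)=\epsilon u$.

Let $y_1:P^*\to P$ be contraction with $y$, and let $y_2:P\to P^*$ be given by $y_2(\beta)=y\wedge\beta\wedge(\cdot)$. Both compositions of $y_1$ and $y_2$ are equal to $-\frac12y\wedge y$. The operator $c_x=u^{-1}\tau_x$ is
\[
c_x(\alpha,\beta)=(Ny_2\beta+Nt\alpha,\ y_1\alpha-Nt\beta),
\]
so $c_x^2=-\frac N2q(x)$. Thus $L_\Q$ is an 8-dimensional module over the Clifford algebra of a non-degenerate 7-dimensional space, and it is absolutely irreducible.

For an orthogonal basis $x_1,\dots,x_7$ of $\Lambda_\Q$, the product $c_{x_1}\cdots c_{x_7}$ is central, hence a non-zero scalar. It is multiplied by $\epsilon$ when each $x_i$ is replaced by $gx_i$. Therefore
\[
\tau_{x_1}\tau_{x_2}^{-1}\tau_{x_3}\tau_{x_4}^{-1}\tau_{x_5}\tau_{x_6}^{-1}\tau_{x_7}
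\]
is a non-zero multiple of $u$, and $\phi$ multiplies it by $\epsilon$.

\step2 The lattice
\[
L'=\sum_{x\in\Lambda}\tau_x(L)=P\oplus NP^*\subset L^*
\]
is $\phi$-invariant. By the formula for $\tau_x$, a vector $x\in\Lambda_\Q$ satisfies $\tau_x(L)\subset L'$ if and only if $x\in\Lambda$.

The form $(Nu-\tau_\xi)/2N$ equals $\alpha'(\beta)$, so it maps $L$ to $L'$. The same holds for its image $(\epsilon Nu-\tau_{g\xi})/2N$ under $\phi$. Subtracting $\epsilon$ times the first form from the second, we obtain $(g\xi-\epsilon\xi)/2N\in\Lambda$. Since $\xi/2N$ generates $\Lambda^*/\Lambda$, this finishes the proof.
\end{proof}

\section{Automorphisms of the cohomology of a Hilbert scheme}\label{s:ring}

Let $S$ be a K3 surface and $M=S^{[n]}$, $n\geq2$. The ring $H^*(M,\Z)$ is torsion-free and concentrated in even degrees \cite{M1}. Let $2\delta$ be the class of the exceptional divisor. Let $p\in H^4(M,\Z)$ be the class of the locus of subschemes containing a given point of $S$.

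Denote by $\mathcal A$ the group of graded ring automorphisms of $H^*(M,\Z)$ which fix $c_2(M)$. Diffeomorphisms act through $\mathcal A$, because $p_1(M)=-2c_2(M)$.

\begin{theorem}\label{ring}
The group $\mathcal A$ acts on $\Lambda$ through $\pm\Mon^2$. For $n\neq3$ this action is faithful.
\end{theorem}

\begin{proof}
As before, $\mathcal A$ preserves $q$. For $n=2,3$ we have $O(\Lambda)=\pm\Mon^2$, and for $n=2$ the rational cohomology is generated by $H^2$. So let $n\geq4$. The first step adapts Markman's argument for monodromy operators.

\step1 Put $Q=H^4(M,\Z)/(\Lambda\cdot\Lambda)$. The following facts are proved in \cite{M2}; see also \cite[Theorem 9.3]{M3}. The group $Q$ is an even unimodular lattice of rank 24. The image of $c_2(M)$ in $Q$ is twice a primitive vector $c$ of square $2n-2$. There is an isometry $e:\Lambda\to c^\perp$ which commutes with the monodromy up to sign.

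The kernel of $\mathcal A\to O(\Lambda)$ is finite. Indeed, it commutes with the Lefschetz triples and with $W$, so it preserves the positive definite Hodge--Riemann form. Hence $\mathcal A$ has a normal subgroup $\mathcal A_0$ of finite index which consists of monodromy operators commuting with $e$.

By the Borel density theorem, $\Lambda_\Q$ is an absolutely irreducible $\mathcal A_0$-module. As $Q_\Q=e(\Lambda_\Q)\oplus\Q c$, the map $e$ spans $\Hom_{\mathcal A_0}(\Lambda_\Q,Q_\Q)$. For $\phi\in\mathcal A$ this gives $\phi e=\epsilon\, e\phi$, and $\epsilon=\pm1$ since $e(\Lambda)$ is primitive.

Thus $\phi$ is an isometry of the unimodular lattice $Q$ fixing $c$. It therefore acts trivially on the discriminant group of $c^\perp$, and so acts on $\Lambda^*/\Lambda$ as $\epsilon$. This proves the first assertion.

\step2 Suppose that $\phi$ is trivial on $\Lambda$. Then $\epsilon=1$, because $\Lambda^*/\Lambda$ is cyclic of order $2n-2>2$. So $\phi$ is trivial on $Q$ and on $\Lambda\cdot\Lambda$. Having finite order, it is trivial on $H^4$. Lemma \ref{rigid} below implies $\phi=1$.
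\end{proof}

\begin{lemma}\label{rigid}
A graded ring automorphism $\phi$ of $H^*(S^{[n]},\Q)$ which fixes $p$ and all of $H^2$ is the identity.
\end{lemma}

\begin{proof}
{\bf Step 1:} Put $V=H^*(S,\Q)$, and let $V_m$ be the copy of $V$ formed by the creation operators $\mathfrak q_m(\beta)$, $\beta\in V$. By \cite{Na},
\[
H^*(S^{[n]},\Q)=\bigoplus_\mu V_\mu,\qquad V_\mu=\bigotimes_{m=1}^n\Sym^{\mu_m}V_m .
\]
Here $\mu$ runs over the partitions of $n$, and $\mu_m$ is the number of parts equal to $m$. The $V_\mu$ are pairwise non-isomorphic, absolutely irreducible modules over $\bigoplus_{m=1}^n\mathfrak{sl}(V_m)$. Let $\mathfrak l$ be the subalgebra of elements commuting with $\phi$. We show that $\mathfrak l$ is the whole algebra.

A class $\gamma\in H^{>0}(S)$ defines the class $\sum_i\mathrm{pr}_i^*\gamma$ on the symmetric product. Let $\hat\gamma$ be its pullback to $S^{[n]}$; in particular $p=\widehat{\rm pt}$. Multiplication by $\hat\gamma$ is the derivation $\mathfrak q_m(\beta)\mapsto m\,\mathfrak q_m(\gamma\beta)$.

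Identify $V$ with $V_m$ by sending $\beta\in H^{2j}(S)$ to $m^j\mathfrak q_m(\beta)$, and let $e_\gamma$ be multiplication by $\gamma$ on $V$. For $\alpha\in H^2(S)$, multiplication by $\hat\alpha$ becomes the diagonal element $(e_\alpha)_m$. Multiplication by $p$ becomes $(m^{-1}e_{\rm pt})_m$. Both lie in $\mathfrak l$, and so does the grading operator, which is diagonal.

The third member of an $\mathfrak{sl}_2$-triple is determined by the other two. Hence $\mathfrak l$ contains the diagonal copy of the algebra generated by the Lefschetz triples of $S$. This is $\mathfrak{so}(V)$ for the Mukai pairing.

Write $\mathfrak{sl}(V)=\mathfrak{so}(V)\oplus\mathfrak p$, where $\mathfrak p$ consists of the traceless self-adjoint operators. Then $\mathfrak p$ is an irreducible $\mathfrak{so}(V)$-module containing $e_{\rm pt}$, and $[\mathfrak p,\mathfrak p]=\mathfrak{so}(V)$. So $(m^{-1}a)_m\in\mathfrak l$ for all $a\in\mathfrak p$. Taking brackets, we get $(m^{-2j-1}a)_m\in\mathfrak l$ for all $j\geq0$. By the Vandermonde determinant, $\mathfrak l$ contains each of the $n$ copies of $\mathfrak p$, and these generate the whole algebra.

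\step2 By Schur's lemma, $\phi$ acts on each $V_\mu$ by a scalar $\epsilon_\mu$. For $\mu=(1,\dots,1)$ this scalar is 1, since $V_\mu$ contains the unit.

By Lehn's formula \cite{Le}, multiplication by $\delta$ is a sum of terms which merge two parts of $\mu$ and terms which split one part. The former replace $\mathfrak q_i(\beta)\mathfrak q_j(\beta')$ by $ij\,\mathfrak q_{i+j}(\beta\beta')$, up to a sign convention. So multiplication by $\delta$ has a non-zero component $V_\mu\to V_{\mu'}$ whenever $\mu'$ is obtained from $\mu$ by merging two parts. Since $\phi(\delta)=\delta$, we get $\epsilon_\mu=\epsilon_{\mu'}$. Hence all the scalars are equal to 1.
\end{proof}

\section{A mod 4 index on the mapping torus}\label{s:index}

In this section $X$ is a closed connected spin manifold of real dimension $8k$. We assume that $H^*(X,\Z)$ is torsion-free and concentrated in even degrees. Then the Chern character is injective on the topological K-theory $K^0(X)$.

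For $U\in K^0(X)$, let $\bar U$ be its complex conjugate, and put $\ind U=\int_X\hat A(X)\ch U$. We have $\ind\bar U=\ind U$. Therefore $U\mapsto\ind(U\bar U)$ is additive modulo 2.

\begin{definition}
The {\bf line bundle ideal} $J(X)\subset K^0(X)$ is the ideal generated by the classes $L-1$, where $L$ is a topological complex line bundle.
\end{definition}

\begin{theorem}\label{index}
Suppose that a diffeomorphism $f$ of $X$ acts on $H^{2j}(X,\Z)$ as $(-1)^j$ for all $j$. Then there is a group homomorphism
\[
G:K^0(X)/J(X)\to\Z/4,\qquad G(U)\equiv\ind(U\bar U)\pmod 2 .
\]
In particular, if $mU\in J(X)$ for some $m\equiv2\pmod4$, then $\ind(U\bar U)$ is even.
\end{theorem}

\begin{proof}
{\bf Step 1:} The map $f$ preserves the orientation. It also preserves the spin structure, which is unique. Let $T\to S^1$ be the mapping torus of $f$, and choose a metric and a spin structure on its vertical tangent bundle.

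In dimension $8k$ the half-spinor bundles are real. A real vector bundle $V$ on $T$ thus gives a family of real Dirac operators on the fibers, with index in $KO(S^1)$ \cite{AS}. Let $w(V)\in\Z/2$ be the first Stiefel--Whitney number of this index, that is, of its determinant line. It is additive in $V$.

Let $E$ be a complex bundle on $X$, and $\phi:E\to E$ an antilinear bundle automorphism covering $f$. Gluing by $\phi$ gives a real bundle $E_\phi$ on $T$, and
\begin{equation}\label{anti}
w(E_\phi)\equiv\ind E\pmod2 .
\end{equation}
To see this, cut the circle open. We get a path of complex linear Fredholm operators of complex index $\ind E$, whose real determinant lines have the complex orientation. The two ends are identified by an antilinear isomorphism. Such an isomorphism changes the orientation of a $d$-dimensional complex space by $(-1)^d$. Applying this to the kernel and the cokernel gives \eqref{anti}.

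\step2 Let $E$ be a complex bundle of rank greater than $8k$. The bundles $f^*E$ and $\bar E$ have the same Chern character. They are stably isomorphic, hence isomorphic, so an antilinear $\phi$ exists.

Two choices of $\phi$ differ by a complex automorphism of $E$. The obstructions to deforming this automorphism to the identity lie in $H^i(X,\pi_i(\mathrm U))$, where $\mathrm U$ is the stable unitary group. These groups vanish, so $\phi$ is unique up to homotopy.

Let $\Herm(E)\subset E\otimes\bar E$ be the real subbundle of Hermitian tensors. It is preserved by $\phi\otimes\phi$, so it defines a real bundle on $T$. Let $F(E)\in\Z/2$ be the value of $w$ on this bundle. It depends only on $E$. The natural isomorphism
\[
\Herm(E\oplus E')\cong\Herm(E)\oplus\Herm(E')\oplus(E\otimes\bar E'),
\]
together with \eqref{anti}, gives
\[
F(E\oplus E')=F(E)+F(E')+\ind(E\bar E')\quad\text{in }\Z/2 .
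\]

\step3 Put $G(E)=\ind(E\bar E)+2F(E)\in\Z/4$. Then
\[
G(E\oplus E')-G(E)-G(E')=2\ind(E\bar E')+2\ind(E\bar E')=0 .
\]
So $G$ extends to a homomorphism on $K^0(X)$, with the required reduction modulo 2.

Let $L$ be a line bundle. It admits an antilinear lift of $f$, because $f^*c_1(L)=-c_1(L)$. This lift preserves the positive ray in $\Herm(L)$, so the corresponding real line bundle on $T$ is trivial. Since $\Herm(L\otimes E)=\Herm(L)\otimes\Herm(E)$, we get $G(L\otimes E)=G(E)$. Hence $G$ vanishes on $J(X)$.

Finally, if $mU\in J(X)$ with $m\equiv2\pmod4$, then $2G(U)=0$ in $\Z/4$, so $G(U)$ is even.
\end{proof}

\section{Curves of genus two and K-theory of the Hilbert scheme}\label{s:class}

\begin{theorem}\label{class}
Let $M$ be of type $K3^{[n]}$ with $n$ even. Then there are $U\in K^0(M)$ and $m\equiv2\pmod4$ such that $mU\in J(M)$ and $\ind(U\bar U)$ is odd.
\end{theorem}

We first construct such a class on a fourfold, using only the line bundles in a hyperplane of $H^2$. This restriction allows us to transport it to higher dimensions.

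\begin{lemma}\label{fourfold}
Let $Y$ be of type $K3^{[2]}$. Let $\delta,\lambda\in H^2(Y,\Z)$ be orthogonal classes of square $-2$, with $\delta^\perp$ unimodular, and let $k$ be an odd integer. Let $\Lambda_0\subset H^2(Y,\Z)$ be the kernel of the functional which equals $k$ on $\delta$ and $q(\lambda,\cdot)$ on $\delta^\perp$. Let $J_0\subset K^0(Y)$ be the ideal generated by the classes $L-1$ with $c_1(L)\in\Lambda_0$.

Then there are $B\in K^0(Y)$ and $m\equiv2\pmod4$ such that $mB\in J_0$, and the leading term of $\ch B$ is a class $b\in H^4(Y,\Z)$ with $\int_Yb^2$ odd.
\end{lemma}

\begin{proof}
{\bf Step 1:} Every isometry $H^2(Y,\Z)\to H^2(S^{[2]},\Z)$ is, up to sign, a parallel transport operator. So we may assume that $Y=S^{[2]}$, that $\pm2\delta$ is the exceptional divisor, and that $\delta^\perp=H^2(S,\Z)$. The Fujiki relation reads
\begin{equation}\label{fujiki}
\int_Yxyzz'=q(x,y)q(z,z')+q(x,z)q(y,z')+q(x,z')q(y,z).
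\end{equation}
The class $p$ is represented by the blow-up of $S$ at a point. For $x,y\in\delta^\perp$ we have
\[
\int p^2=1,\qquad\int p\,xy=q(x,y),\qquad\int p\,x\delta=0,\qquad\int p\,\delta^2=-1 .
\]
Let $x_1,\dots,x_{22}$ be a basis of $\delta^\perp$, and $(q^{ij})$ the inverse Gram matrix. Then
\begin{equation}\label{ten}
10\,p=\delta^2+\tfrac12\sum_{i,j}q^{ij}x_ix_j .
\end{equation}
Indeed, $H^4(Y,\Q)=\Sym^2H^2(Y,\Q)$, and by \eqref{fujiki} the right side pairs with $xy$, $x\delta$ and $\delta^2$ to give $(-2+12)q(x,y)$, $0$ and $12-22$. Since $\delta^\perp$ is even and unimodular, the right side is a polynomial with integer coefficients.

\step2 We may tensor all groups with the localization $\Z_{(2)}$, and clear odd denominators at the end. The vectors $x_i-k^{-1}q(\lambda,x_i)\delta$ then form a basis of $\Lambda_0$. Substituting them into \eqref{ten} and using $q(\lambda)=-2$, we obtain
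\[
10\,p\equiv(1-k^{-2})\,\delta^2\pmod{\Lambda_0\cdot H^2}.
\]
Put $b=5p-\frac12(1-k^{-2})\delta^2$, so that $2b\in\Lambda_0\cdot H^2$. Since $k^2\equiv1\pmod 8$, we have $b\equiv p\pmod2$. Hence $\int b^2$ is odd.

\step3 We show that $H^6=\Lambda_0\cdot H^4$. By Poincar\'e duality and Nakayama's lemma, it suffices to find, for each $y\in H^2$ not divisible by 2, classes $x\in\Lambda_0$ and $c\in H^4$ with $\int xyc$ odd.

Suppose that $y\equiv\delta\pmod2$. Take $c=p$, and take $x\in\Lambda_0$ whose $\delta$-coordinate is odd. Such an $x$ exists because $\lambda$ is primitive in the unimodular lattice $\delta^\perp$.

Otherwise $y$ is non-zero in $H^2/(2H^2+\Z_{(2)}\delta)$. The form $q$ makes this quotient a symplectic space of dimension 22 over $\Z/2$, and $\Lambda_0$ maps onto it. Choose two orthogonal symplectic pairs $(y,z)$ and $(x,z')$ in it, lifting $x$ to $\Lambda_0$. By \eqref{fujiki}, the class $c=zz'$ works.

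Also $H^8=\Lambda_0\cdot H^6$, since $\Lambda_0$ contains a primitive vector.

\step4 The associated graded ring of $K^0(Y)$ for the skeleton filtration is $H^*(Y)$, and $L-1$ has leading term $c_1(L)$. By Step 3, $J_0$ contains all classes of filtration at least 6. Let $B$ be any class with leading term $b$. By Step 2, $2B$ lies in $J_0$ modulo filtration 6. So $2B\in J_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
For $n=2$, apply Lemma \ref{fourfold} to $Y=M$ with any $\lambda$ and $k$, and take $U=B$. Now let $n\geq4$. The subvariety $Z$ below is a standard Brill--Noether locus; compare \cite{M0}.

\step1 The statement is topological. So we may take $M=S^{[n]}$, where $\operatorname{Pic}S=\Z H$ with $H$ ample and $H^2=2$. Every curve $C\in|H|$ is integral of arithmetic genus 2, with $\omega_C=\mathcal O_C(H)$.

Let $Y$ be the moduli space of torsion-free sheaves of rank one on these curves, with Euler characteristic $1-n$. Their Mukai vector is $v=(0,H,1-n)$, and $v^2=2$. So $Y$ has type $K3^{[2]}$. Since $n-1$ is odd, there is a universal sheaf $\mathcal F$ on $Y\times S$.

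Let $Z\subset M\times|H|$ be the scheme of pairs $(\zeta,C)$ with $\zeta\subset C$. It has two maps
\[
\iota:Z\to M,\quad(\zeta,C)\mapsto\zeta,\qquad\qquad
\pi:Z\to Y,\quad(\zeta,C)\mapsto I_{\zeta/C}(H).
\]
For $F\in Y$ with support $C$ we have $H^0(F)=0$, because $\chi(F)<\chi(\mathcal O_C)$. Hence $\Hom(F,\omega_C)=H^1(F)^*$ has dimension $n-1$. The Abel map $\pi$ is the $\PP^{n-2}$-bundle with fibers $\PP\Hom(F,\omega_C)$; see \cite{AK}. In particular, $Z$ is smooth of dimension $n+2$.

The scheme-theoretic fibers of $\iota$ are linear subspaces of $|H|$. Two distinct curves of $|H|$ meet in a scheme of length $2<n$, so $\iota$ is a closed embedding. Its codimension is $n-2$.

Every holomorphic 2-form on $Z$ is pulled back from $Y$. Hence the relative tangent bundle $T_\pi$ is orthogonal to $TZ$ for the symplectic form of $M$. Comparing ranks, we see that it is the whole orthogonal complement. So the normal bundle of $Z$ is $T_\pi^*$. For $b\in H^4(Y,\Z)$, this gives
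\begin{equation}\label{square}
\int_M(\iota_*\pi^*b)^2=\int_Z\pi^*b^2\cdot c_{n-2}(T^*_\pi)=(n-1)\int_Yb^2 .
\end{equation}

\step2 Identify $K^0(S)$ with the Mukai lattice, with the pairing
\[
\langle(r,c,t),(r',c',t')\rangle=cc'-rt'-r't .
\]
For a family $\mathcal E$ of sheaves on $S$ and $w\in K^0(S)$, put $\theta_{\mathcal E}(w)=c_1\big(\mathrm{pr}_!(\mathcal E\cdot w^\vee)\big)$, where $\mathrm{pr}$ is the projection to the base of the family. This is additive in $\mathcal E$. If $w$ is orthogonal to the Mukai vector of the sheaves, it is unchanged when $\mathcal E$ is twisted by a line bundle from the base. The map $\theta_{\mathcal F}:v^\perp\to H^2(Y,\Z)$ is an isometry \cite{Yo}.

Let $\mathcal I$ be the universal ideal sheaf on $M\times S$. On $Z\times S$ there is an exact sequence
\[
0\to N_1\boxtimes\mathcal O_S\to(\iota\times1)^*\mathcal I(H)\to(\pi\times1)^*\mathcal F\otimes N_2\to0,
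\]
where $N_1,N_2$ are line bundles on $Z$. Let $s=(1,0,1)$ be the Mukai vector of $\mathcal O_S$. For $w$ orthogonal to $s$ and $v$, we get
$\iota^*\theta_{\mathcal I(H)}(w)=\pi^*\theta_{\mathcal F}(w)$. So the sublattice $\Lambda_0=s^\perp\cap v^\perp$ of $H^2(Y,\Z)$ satisfies
\begin{equation}\label{extend}
\pi^*\Lambda_0\subset\iota^*H^2(M,\Z).
\end{equation}

\step3 We check that $\Lambda_0$ has the form required in Lemma \ref{fourfold}. Choose $D\in H^2(S,\Z)$ with $D^2=0$ and $DH=1$. Put
\[
u=(0,D,0),\qquad\delta=v-2u,\qquad\lambda=s-(n-1)u .
\]
Then $\delta\in v^\perp$ has square $-2$. Its orthogonal complement in $v^\perp$ is $u^\perp\cap v^\perp$. This is unimodular, since $u^2=0$ and $\langle u,v\rangle=1$.

We have $\langle s,u\rangle=0$ and $\langle s,v\rangle=n-1$. Therefore $\lambda\in u^\perp\cap v^\perp$ and $\lambda^2=-2$. The functional $\langle s,\cdot\rangle$ equals $\langle\lambda,\cdot\rangle$ on $u^\perp\cap v^\perp$, and takes the odd value $k=n-1$ on $\delta$.

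\step4 Take $B$, $b$ and $m$ from Lemma \ref{fourfold}, and put $U=\iota_!\pi^*B\in K^0(M)$. By \eqref{extend} and the projection formula, $\iota_!\pi^*J_0\subset J(M)$. Hence $mU\in J(M)$.

The leading term of $\ch U$ is $\iota_*\pi^*b$, which lies in the middle cohomology $H^{2n}(M)$. As $n$ is even, $\ch\bar U$ has the same leading term. By \eqref{square},
\[
\ind(U\bar U)=(n-1)\int_Yb^2,
\]
and this number is odd.
\end{proof}

\section{Connected components of the Teichm\"uller space}

\begin{proof}[Proof of Theorem \ref{main}]
The Kummer case is Theorem \ref{kummer}. For OG6 and OG10 we have $O(\Lambda)=\pm\Mon^2$. For the type $K3^{[n]}$, Theorem \ref{ring} gives $\Phi(\Gamma)\subset\pm\Mon^2$.

Let $M$ have type $K3^{[n]}$ with $n$ even, and suppose that $\Phi(\Gamma)\neq\Mon^2$. Since $\Phi(\Gamma)$ contains $\Mon^2$, some diffeomorphism $f$ acts on $H^2$ as $-1$. The operator equal to $(-1)^j$ on $H^{2j}$ belongs to $\mathcal A$ and agrees with $f^*$ on $H^2$. By Theorem \ref{ring}, it is equal to $f^*$.

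The manifold $M$ is spin, its real dimension $4n$ is divisible by 8, and its cohomology is even and torsion-free. So Theorem \ref{index} applies. It contradicts Theorem \ref{class}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{components}]
By Ehresmann's theorem, $\Gamma$ acts transitively on $\pi_0(\Teich')$. The stabilizer of the component of $I$ is $\Mon_I$. Therefore the set of $K$-orbits is $\Phi(\Gamma)/\Mon^2$, and the first two assertions follow from Theorem \ref{main}.

Let $M$ have type $K3^{[n]}$, and let $\gamma\in K\cap\Mon_I$. Then $\gamma$ preserves the component of $I$ and commutes with the period map. By the global Torelli theorem \cite{V}, a very general point $I'$ of this component is determined by its period, so $\gamma$ fixes $I'$. Thus $\gamma$ is represented by an automorphism of $(M,I')$ which is trivial on $H^2$.

Such an automorphism is the identity, by \cite[Proposition 10]{Be} and the deformation invariance of this group of automorphisms \cite{HT}. Hence $K\cap\Mon_I=1$. For even $n$ we also have $\Gamma=K\cdot\Mon_I$. So the action is simply transitive, and $\Gamma=K\rtimes\Mon_I$ with $\Mon_I\cong\Mon^2$.

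Finally, Fu, Wang and Zheng proved that a hyperk\"ahler manifold with $b_2=23$ has type $K3^{[n]}$ if $n=2$ \cite{FWZ1} or $n\geq10$ \cite{FWZ2}. In these cases $\Teich'=\Teich$. This is the only place where we use their results.
\end{proof}

\begin{remark}
We have not proved $\Phi(\Gamma)=\Mon^2$ for all known types. For $K3^{[n]}$ with odd $n\geq3$, for OG6 and for OG10, exactly one question remains: whether some diffeomorphism acts on $H^2$ as $-1$. These manifolds have no odd rational cohomology, so Claim \ref{odd} does not apply. Their real dimension is $4$ modulo $8$, where the half-spinor bundles are quaternionic, so Theorem \ref{index} does not apply either.
\end{remark}

\end{document}
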